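\documentclass[twoside,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Proposition}[lemma]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{Definition}[lemma]{Definition}
\newtheorem{Remark}[lemma]{\sc Remark}
\newtheorem{Example}[lemma]{\sc Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RL}{\mathcal{RL}}
\newcommand{\cont}{2^{\aleph_0}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ab}{\overline{A}}

\title{A converse to the rational model theorem for curved absolute $\mathcal{L}_\infty$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

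\begin{document}

\begin{abstract}
Roca i Lucio proved that the unit $X\to\RL(X)$ of the integration adjunction for curved absolute $\mathcal{L}_\infty$-algebras is a rational equivalence when $X$ is nilpotent of finite type. In this article, we prove the converse, up to rational equivalence, for all finite complexes. More generally, we prove it for finite type spaces which have finite Lusternik--Schnirelmann category or a solvable fundamental group. Thus such a space is $\Q$-good if and only if its Bousfield--Kan completion is nilpotent. Otherwise, some rational homology group of the completion has the dimension of the continuum, and for a complex of dimension $N$ this happens in degree at most $N(N+2)$. We also show that the criterion fails for spaces which are not of finite type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\textbf{Global picture.} A Lie model of a space is useful to the extent that the space can be recovered by integrating it. In \cite{RiL}, V. Roca i Lucio builds an adjunction $\mathcal{L}\dashv\mathcal{R}$ between simplicial sets and curved absolute $\mathcal{L}_\infty$-algebras. His rational model theorem says that the unit
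\[
\eta_X: X\longrightarrow \RL(X)
\]
is a rational equivalence if $X$ is nilpotent and of finite type. For connected $X$ of finite type, he also identifies $\eta_X$ with the Bousfield--Kan completion $X\to\Q_\infty X$. This identification is now known without finiteness assumptions for complete dg Lie algebras, by Y. F\'elix, M. Fuentes and A. Murillo \cite{FFM}, and for complete curved Lie algebras, by R. Campos and M. Fuentes \cite{CF}. In all these theories, the model of $X$ recovers $X$ rationally exactly when $X$ is $\Q$-\textit{good}, meaning that $X\to\Q_\infty X$ is a rational equivalence.

\medskip

\textbf{Motivations.} This leaves the problem of deciding which spaces are $\Q$-good. Spaces which are rationally equivalent to nilpotent ones are. Proving that a finite complex is $\Q$-bad is harder. The first example, $S^1\vee S^1$, is due to S. O. Ivanov and R. Mikhailov \cite{IM19}. Recently, N. Golub \cite{Golub} proved that a wedge $X\vee X'$ of connected complexes is $\Q$-bad whenever $\HH_1(X)\neq0$ and $\widetilde{\HH}_*(X')\neq0$. Both proofs write down cycles and detect them in a quotient built from power series.

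\medskip

One would like to know whether nilpotence is the only reason for a space to be $\Q$-good. A closely related question was asked by Y. F\'elix, S. Halperin and J.-C. Thomas in \cite{FHT2}, see \cite[Question 1]{Zhou}.\footnote{The September 2024 version of \cite{Zhou} states that every minimal Sullivan algebra with cohomology of finite type computes the cohomology of its realization. This is incompatible with \cite{IM19}, with \cite{Golub} and with our results. The argument given there exchanges the chain functor with an inverse limit.} The goal of this article is to show that it is the only reason, for a class of spaces which contains every finite complex.

\medskip

\textbf{Framework and methods.} We construct no cycles. The completion $Y$ of a finite type space is the limit of a tower of countable simplicial sets $Y^k$, so its simplices form Polish spaces. If $Y$ has little homology, then many cycles bound. But a bounding chain has only countably many possible combinatorial shapes and images in $Y^k$. By Baire's theorem, these data are generically locally constant. Now $n$ chains which share these data are the coordinates of a single chain in the fiber power $Y\times_{Y^k}\cdots\times_{Y^k}Y$. This bounds the cohomology of the Sullivan algebras of all fiber powers, and a growth estimate for tensor powers then bounds that of the fiber of $Y\to Y^k$.

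\medskip

Some of these ideas have predecessors. Baire category was applied to the discrete homology of free pro-$p$ groups in \cite{IM18}. Our use of Mycielski's theorem follows J. Pawlikowski's proof \cite{Paw} of Shelah's dichotomy for fundamental groups of Peano continua. Finiteness of tensor powers is the main tool of R. Bieri and J. Groves in \cite{BiGr}. Lemma \ref{lem:grade} is a variant of the grade theorem of \cite[Section 35]{FHT1}.

\medskip

\textbf{Main results.} The first result is the converse to the rational model theorem.

\begin{theoremintro}[Theorem \ref{thm:main}]\label{A}
Let $X$ be a connected finite type simplicial set. Suppose that $X$ has finite Lusternik--Schnirelmann category, or that $\HH_i(X)=0$ for large $i$, or that the Malcev Lie algebra of $\pi_1(X)$ is solvable. The following are equivalent.
\begin{enumerate}
\item The unit $\eta_X:X\to\RL(X)$ is a rational equivalence.
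\item The space $\RL(X)$ is nilpotent.
\item There is a rational equivalence from $X$ to a nilpotent space.
\item The minimal Sullivan model of $X$ has finitely many generators in each degree.
\item One has $\dim \HH_i(\RL(X))<\cont$ for all $i$.
\end{enumerate}
If $\HH_i(X)=0$ for $i>N$, it suffices to check \textup{(5)} for $i\leq N(N+2)$.
\end{theoremintro}

It is deduced from the following theorem, which needs none of the three hypotheses.

\begin{theoremintro}[Theorem \ref{thm:fibers}]\label{B}
Let $\Lambda V$ be a minimal Sullivan algebra on countably many generators, whose realization satisfies $\dim\HH_i(\langle\Lambda V\rangle)<\cont$ for $i\leq p$. Let $W\subseteq V$ be a finite dimensional graded subspace with $dW\subseteq\Lambda W$. Then $\HH^j(\Lambda(V/W))$ is finite dimensional whenever $j\,(1+\dim W^1)\leq p$.
\end{theoremintro}

We obtain obstructions which are easy to check, and a classification in dimension two.

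\begin{theoremintro}[Theorem \ref{thm:numerical}]
Let $X$ be a connected finite complex of dimension $N$ with $\HH_1(X)\neq0$. If $X$ is $\Q$-good, then $\chi(X)=0$ and the Malcev Lie algebra of $\pi_1(X)$ has dimension at most $N$. If $N=2$, then $X$ is $\Q$-good if and only if it has the rational cohomology algebra of $S^1$ or of $S^1\times S^1$.
\end{theoremintro}

These results apply to complexes with no wedge decomposition. For wedges, \cite{Golub} remains more precise, since it needs no finiteness assumption and gives an exact degree.

\medskip

The simplest statement one could hope for is that an arbitrary space is $\Q$-good if and only if its completion is nilpotent. This is false.

\begin{theoremintro}[Theorem \ref{thm:example}]
The classifying space of the discrete group $\Q[[x]]\rtimes(1+x\Q[[x]])$ is equivalent to its $\Q$-completion, hence is $\Q$-good, and it is not nilpotent.
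\end{theoremintro}

We do not know whether Theorem \ref{A} holds for all connected finite type spaces. Remark \ref{rem:open} describes the case which is left.

\subsection*{Conventions}
Homology and cochains have rational coefficients, and chains are unnormalized. A \textit{rational equivalence} is a map inducing an isomorphism in rational homology. As in \cite{RiL}, a simplicial set is of \textit{finite type} if its integral homology groups are finitely generated. Sullivan algebras are graded cohomologically, with generators in degrees $\geq1$. Our references for them are \cite{BG,FHT1,FHT2}. Finite sets count as countable.

\section{Realizations as Polish simplicial sets}

In this section, we topologize the realization of a Sullivan algebra, and we show that locally constant cochains detect the cohomology of the algebra. Until the end of Section \ref{sec:fibers}, we fix a minimal Sullivan algebra $A=(\Lambda V,d)$ with $V$ of countable dimension.

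\subsection{Stages and boxes}

\begin{Definition}[Stage]
A \textit{stage} is a finite dimensional graded subspace $W\subseteq V$ such that $dW\subseteq\Lambda W$. Its \textit{fiber} and its \textit{fiber powers} are the minimal Sullivan algebras
\[
\Ab_W=\Q\otimes_{\Lambda W}A=\Lambda(V/W)~,\qquad
A_W^{[n]}=A\otimes_{\Lambda W}\cdots\otimes_{\Lambda W}A\quad(n\text{ factors})~.
\]
\end{Definition}

By the Sullivan condition, any stage occurs in a sequence of stages $0=W_0\subseteq W_1\subseteq\cdots$ with union $V$ and with $\dim W_m/W_{m-1}\leq1$. Given such a sequence, we write
\[
Y=\langle A\rangle=\mathrm{Hom}(A,\Omega_\bullet)~,\qquad Y^m=\langle\Lambda W_m\rangle~,
\]
where $\Omega_\bullet$ is the simplicial algebra of polynomial forms. We use three standard facts.

\begin{enumerate}
\item[(R1)] One has $Y=\lim_m Y^m$. Each $Y^m$ has a single vertex and countably many simplices. The map $Y^m\to Y^{m-1}$ is an isomorphism or a principal $K(\Q,e)$-fibration with $e\geq1$. In particular, $Y\to Y^m$ is a Kan fibration.
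\item[(R2)] The fiber of $Y\to Y^m$ is $\langle\Ab_{W_m}\rangle$, and the $n$-fold fiber product of $Y$ over $Y^m$ is $\langle A^{[n]}_{W_m}\rangle$.
\item[(R3)] Integration of forms is a natural cochain map $A\to C^*(Y)$. It is a quasi-isomorphism if $V$ is finite dimensional in each degree \cite[Theorem 5.4]{FHT2}.
\end{enumerate}

For a finite simplicial set $K$, let $Y(K)$ be the set of maps $K\to Y$. It is the limit of the countable discrete sets $Y^m(K)$, hence a zero-dimensional Polish space. The topology does not depend on the sequence of stages, and morphisms of algebras induce continuous maps.

\begin{Definition}[Box]
An $m$-\textit{box} in $Y(K)$ is a non-empty fiber of $Y(K)\to Y^m(K)$. Boxes form a basis of the topology.
\end{Definition}

\begin{lemma}\label{lem:open}
Let $K\subseteq L$ be an inclusion of finite simplicial sets which is a weak equivalence. The restriction $Y(L)\to Y(K)$ maps each $m$-box onto an $m$-box. In particular, it is open.
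\end{lemma}

\begin{proof}
This is the lifting property of $K\subseteq L$ against the Kan fibration $Y\to Y^m$.
\end{proof}

\subsection{Locally constant cochains}
The locally constant functions $Y_q\to\Q$ form a subcomplex of $C^*(Y)$, whose cohomology we denote by $\HH^*_{\lc}(Y)$. Integration lands in this subcomplex, because each element of $A$ lies in some $\Lambda W_m$.

\begin{Proposition}\label{prop:inj}
The map $\HH^p(A)\to\HH^p_{\lc}(Y)$ is injective for all $p$.
\end{Proposition}

\begin{proof}
We first construct a tower of finite simplicial sets $Z^m$, with a map of towers $Z^m\to Y^m$, such that the relative groups $\HH_i(Y^m,Z^m)$ vanish for $i\leq p$. Let $Z^0$ be a point. Given $Z^{m-1}$, put $E=Z^{m-1}\times_{Y^{m-1}}Y^m$. If $Y^m=Y^{m-1}$, take $Z^m=E$. Otherwise, the relative Serre spectral sequence, whose coefficients are constant by (R1), gives $\HH_i(Y^m,E)=0$ for $i\leq p$.

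The fibration $E\to Z^{m-1}$ is classified by an element of $\HH^{e+1}(Z^{m-1};\Q)$. Since $Z^{m-1}$ is finite, a non-zero multiple of this element is integral. Hence $E$ receives a rational equivalence from the total space of a principal $K(\Z,e)$-fibration over $Z^{m-1}$. This total space has the homotopy type of a CW complex with finite skeleta. Simplicial approximation, applied to its $(p+1)$-skeleton, gives a finite simplicial set $Z^m$ and a map $Z^m\to E$ with $\HH_i(E,Z^m)=0$ for $i\leq p$. This completes the construction.

The limit $Z=\lim_m Z^m$ is a simplicial profinite set, and it maps continuously to $Y$. By compactness, its complex of locally constant cochains is $\mathrm{colim}_m\, C^*(Z^m)$. The composite
\[
\HH^p(A)\longrightarrow\HH^p_{\lc}(Y)\longrightarrow\mathrm{colim}_m\,\HH^p(Z^m)
\]
is the colimit of the injections $\HH^p(\Lambda W_m)\cong\HH^p(Y^m)\to\HH^p(Z^m)$, so it is injective.
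\end{proof}

\subsection{Recollections on Baire category}
Below, $P$ and $P'$ are Polish spaces. Recall that a $G_\delta$ subset of a Polish space is Polish, and that the preimage of a dense $G_\delta$ under a continuous open map is a dense $G_\delta$.

\begin{lemma}\label{lem:dst}\leavevmode
\begin{enumerate}
\item Let $R\subseteq P\times P'$ be a Borel set whose projection to $P$ is comeager. Then $R$ contains the graph of a continuous map defined on a dense $G_\delta$ of $P$. In particular, a Borel map from $P$ to a countable set becomes locally constant after restriction to some dense $G_\delta$.
\item If an analytic equivalence relation on $P$ has fewer than $\cont$ classes, then countably many of its classes have comeager union.
\item Let $\pi:P\to P'$ be continuous and open, and let $D\subseteq P$ be a dense $G_\delta$. The set of $x\in P'$ such that $D\cap\pi^{-1}(x)$ is dense in $\pi^{-1}(x)$ is comeager.
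\item If $P'$ is zero-dimensional, every continuous open surjection $P\to P'$ has a continuous section.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Jankov--von Neumann theorem gives a Baire measurable selection, and such a map is continuous on a dense $G_\delta$. See \cite[18.1, 21.6 and 8.38]{Kec}.

(2) The classes are disjoint and have the Baire property, so only countably many are non-meager. If their union is not comeager, there is a non-empty open set $U$ in which every class is meager. By the Kuratowski--Ulam theorem, the relation is then meager in $U\times U$. Mycielski's theorem gives a Cantor set of pairwise inequivalent points, a contradiction. See \cite[8.41 and 19.1]{Kec}.

(3) Write $D=\bigcap_i O_i$ with each $O_i$ open and dense, and let $(U_j)$ be a countable basis of $P$. The sets $\pi(U_j)\setminus\pi(U_j\cap O_i)$ are nowhere dense. If $x$ avoids all of them, each $O_i$ is dense in $\pi^{-1}(x)$, and so is $D$ by Baire's theorem.

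(4) Apply Michael's zero-dimensional selection theorem \cite{Mic} to the fibers of the map.
\end{proof}

\section{Filling cycles in fiber powers}\label{sec:filling}

In this section, we turn a bound on the size of $\HH_*(Y)$ into a vanishing theorem for fiber powers. We fix $p\geq1$ and a stage $W=W_k$, and we assume that
\[
\dim\HH_i(Y)<\cont\qquad\text{for } i\leq p~.
\]
We write $Y^{[n]}$ for the $n$-fold fiber product of $Y$ over $Y^k$.

\subsection{Generic fillings}
Let $\Sigma_q=\coprod_{r\geq0}\Q^r\times(Y_q)^r$ be the space of ordered formal sums of $q$-simplices, where $\Q$ is discrete. It is a Polish space. Each formal sum defines a chain. Whether this chain is zero depends only on the coefficients and on which of the simplices are equal, so it is a Borel condition.

\begin{lemma}\label{lem:fill}
For $0\leq q\leq p$, there are dense $G_\delta$ subsets $D_q\subseteq Y_q$ with $d_iD_q\subseteq D_{q-1}$, locally constant maps $c_q:D_q\to C_q(Y)$, and continuous maps $h_q:D_q\to\Sigma_{q+1}$, such that
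\begin{equation}\label{eq:fill}
y-c_q(y)=\partial h_q(y)+\sum_{i=0}^q(-1)^ih_{q-1}(d_iy)
\end{equation}
in $C_q(Y)$ for all $y\in D_q$. For $q=0$ the last sum is omitted.
\end{lemma}

\begin{proof}
Take $D_0=Y_0$, $c_0(y)=y$ and $h_0=0$. Let $q\geq1$. The face maps are open by Lemma \ref{lem:open}, so the set $D$ of $q$-simplices with all faces in $D_{q-1}$ is a dense $G_\delta$. For $y\in D$, put
\[
z(y)=y-\sum_i(-1)^ih_{q-1}(d_iy)~.
\]
By \eqref{eq:fill} in degree $q-1$ and the simplicial identities, $\partial z(y)=\sum_i(-1)^ic_{q-1}(d_iy)$. This is a locally constant function on a separable space, so it takes countably many values.

Declare $y$ and $y'$ equivalent if $z(y)-z(y')$ is a boundary. This is an analytic equivalence relation on $D$. The classes with a given value of $\partial z$ inject into $\HH_q(Y)$, so there are fewer than $\cont$ classes in all. By Lemma \ref{lem:dst}(2), there is a countable set $\mathcal{C}\subseteq C_q(Y)$ such that the Borel set
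\[
\{(y,c,h)\in D\times\mathcal{C}\times\Sigma_{q+1}~|~z(y)-c=\partial h\}
\]
has comeager projection to $D$. Here $\mathcal{C}$ is discrete. Lemma \ref{lem:dst}(1) gives $D_q$, $c_q$ and $h_q$.
\end{proof}

Fix a formal sum representing each of the countably many values of $c_q$. Expanding $\partial h_q(y)$ without making any cancellation, we write \eqref{eq:fill} as a formal identity
\begin{equation}\label{eq:formal}
\sum_b\mu_b\,u_b(y)=0~,\qquad \mu_b\in\Q~,\quad u_b(y)\in Y_q~.
\end{equation}

\begin{Definition}[Shape]
The \textit{shape} of $y\in D_q$ consists of
\begin{enumerate}
\item the chain $c_q(y)$, and the lists of coefficients of $h_q(y)$ and of the $h_{q-1}(d_iy)$;
\item the images in $Y^k$ of $y$ and of all the simplices in these formal sums;
\item the partition of the set of indices $b$ in \eqref{eq:formal} defined by equality of the simplices $u_b(y)$.
\end{enumerate}
\end{Definition}

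The shape is a Borel function with countably many values. We shrink $D_1,\dots,D_p$ in turn, using Lemma \ref{lem:dst}(1) and keeping $d_iD_q\subseteq D_{q-1}$, so that the shape is locally constant on each $D_q$.

Choose $y_0\in D_p$. Each non-empty subset $S\subseteq[p]=\{0,\dots,p\}$ determines a face $y_0|_S\in D_{|S|-1}$. For $m\geq k$, let $B_S\subseteq Y_{|S|-1}$ be the $m$-box containing this face, and put
\[
G_S=B_S\cap D_{|S|-1}~.
\]
\textit{We fix $m$ so large that the shape is constant on each $G_S$.} Each $G_S$ is a dense $G_\delta$ of $B_S$, and restriction to a face $T\subseteq S$ maps $G_S$ into $G_T$. For every $n\geq1$, we therefore have a semi-simplicial space $\mathcal{G}$, with
\[
\mathcal{G}_q=\coprod_{|S|=q+1}(G_S)^n~,
\]
and a continuous map $\mathcal{G}\to Y^{[n]}$ which commutes with faces.

\begin{lemma}\label{lem:generic}
Let $\omega$ be a locally constant $p$-cocycle on $Y^{[n]}$. Its pullback to $\mathcal{G}$ is the coboundary of a locally constant cochain.
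\end{lemma}

\begin{proof}
Let $\mathbf{y}=(y_1,\dots,y_n)\in(G_S)^n$, with $|S|=q+1$. The formal sums $h_q(y_1),\dots,h_q(y_n)$ have the same coefficients, and their corresponding simplices have the same image in $Y^k$. Grouping these simplices into $n$-tuples gives a formal sum $\mathbf{h}_q(\mathbf{y})$ of simplices of $Y^{[n]}$, which depends continuously on $\mathbf{y}$.

Now take $S=[p]$. The identities \eqref{eq:formal} for $y_1,\dots,y_n$ have the same coefficients and the same partition. In each block of the partition, the coefficients add up to zero and the tuples $(u_b(y_1),\dots,u_b(y_n))$ are all equal. Hence the identity also holds for these tuples. That is,
\[
\mathbf{y}-\mathbf{c}=\partial\mathbf{h}_p(\mathbf{y})+\sum_i(-1)^i\mathbf{h}_{p-1}(d_i\mathbf{y})\qquad\text{in }C_p(Y^{[n]})~,
\]
where $\mathbf{c}$ is the diagonal image of the constant chain $c_p(y_0)$. Define a function $\xi$ on $\mathcal{G}_{p-1}$ by taking $\omega\circ\mathbf{h}_{p-1}$ and adding the constant $\omega(\mathbf{c})$ on the component indexed by $\{1,\dots,p\}$. It is locally constant. Applying $\omega$ to the last identity gives $\omega=\delta\xi$ on $\mathcal{G}_p$.
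\end{proof}

\subsection{General position}
Let $F$ be the fiber of $Y\to Y^m$. We now deform the barycentric subdivision of each simplex of $F$, continuously, so that all of its pieces lie in the sets $G_S$.

The subdivision $\sd\Delta^q$ is the nerve of the poset of non-empty subsets of $[q]$. For $q\leq p$, consider the maps
\[
\lambda:\sd\Delta^q\to\Delta^q~,\ T\mapsto\max T~,\qquad\qquad
\kappa:\sd\Delta^q\to\Delta^p~,\ T\mapsto|T|-1~.
\]
Both are compatible with the face inclusions $\delta_i:\Delta^{q-1}\to\Delta^q$. The map $\kappa$ sends a non-degenerate simplex $\rho$ isomorphically onto a face $\kappa(\rho)\subseteq[p]$. Let $\theta:\Delta^p\times\Delta^1\to\Delta^p$ be given by $\theta(a,0)=0$ and $\theta(a,1)=a$. Put $L_q=\sd\Delta^q\times\Delta^1$, and let $b_q$ be the composite
\[
L_q\xrightarrow{\ \kappa\times\mathrm{id}\ }\Delta^p\times\Delta^1\xrightarrow{\ \theta\ }\Delta^p\xrightarrow{\ y_0\ }Y\longrightarrow Y^m~.
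\]

\begin{lemma}\label{lem:position}
There are continuous maps $\psi_q:F_q\to Y(L_q)$, for $q\leq p$, such that for every $\tau\in F_q$:
\begin{enumerate}
\item $\psi_q(\tau)$ lifts $b_q$;
\item $\psi_q(\tau)$ restricts to $\tau\circ\lambda$ on $\sd\Delta^q\times\{0\}$, and to $\psi_{q-1}(d_i\tau)$ along $\sd\delta_i\times\mathrm{id}$;
\item $\psi_q(\tau)$ sends $\rho\times\{1\}$ into $G_{\kappa(\rho)}$, for every non-degenerate simplex $\rho$ of $\sd\Delta^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using Lemmas \ref{lem:open} and \ref{lem:dst}(3), we choose by descending induction on $|S|$ dense $G_\delta$ subsets $G'_S\subseteq G_S$ with the following property:
\begin{itemize}
\item[$(\ast)$] if $\max S<q\leq p$ and $y\in G'_S$, then $G'_{S\cup\{q\}}$ meets the fiber of $B_{S\cup\{q\}}\to B_S$ over $y$ in a dense subset.
\end{itemize}
We construct $\psi_q$ by induction on $q$, with $G'$ in place of $G$ in (3).

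Let $K_q=(\sd\Delta^q\times\{0\})\cup(\sd\partial\Delta^q\times\Delta^1)$. Condition (2) prescribes a continuous map $\beta:F_q\to Y(K_q)$ whose values lift $b_q|_{K_q}$. Consider the Polish space
\[
\Psi=\{(\tau,g)\in F_q\times Y(L_q)~|~g\text{ lifts }b_q\text{ and }g|_{K_q}=\beta(\tau)\}~.
\]
The inclusion $K_q\subseteq L_q$ is a weak equivalence. By the lifting property and Lemma \ref{lem:open}, the projection $\Psi\to F_q$ is surjective and open. Let $\Psi'\subseteq\Psi$ be the $G_\delta$ subset where $g(\rho\times\{1\})\in G'_{\kappa(\rho)}$ for all non-degenerate $\rho$. We claim that $\Psi'$ is dense in each fiber $\Psi_\tau$. By Baire's theorem, we may treat one simplex $\rho$ at a time.

If $\rho$ lies in $\sd\partial\Delta^q$, the condition holds by induction. If $\rho$ is a vertex, it holds because $Y_0$ is a point. Otherwise, $\rho$ is the cone with apex $[q]$ on a simplex $\rho'$ of $\sd\partial\Delta^q$. Put $S=\kappa(\rho')$, so that $\max S<q$ and $\kappa(\rho)=S\cup\{q\}$. The simplex $y=\beta(\tau)(\rho'\times\{1\})$ lies in $G'_S$ by induction. Let $\Phi$ be the fiber of $B_{S\cup\{q\}}\to B_S$ over $y$.

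The complex $K'=K_q\cup(\rho\times\{1\})$ is obtained from $K_q$ by gluing a simplex along one of its faces. Hence $K'\subseteq L_q$ is a weak equivalence. Lemma \ref{lem:open}, applied to this inclusion, shows that evaluation on $\rho\times\{1\}$ is an open map $\Psi_\tau\to\Phi$. By $(\ast)$, the preimage of $G'_{\kappa(\rho)}$ is a dense $G_\delta$ of $\Psi_\tau$. This proves the claim.

It follows that an open set $U\subseteq\Psi$ has the same image in $F_q$ as $U\cap\Psi'$. Thus $\Psi'\to F_q$ is an open surjection. By Lemma \ref{lem:dst}(4), it has a continuous section, which defines $\psi_q$.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanishing}
Let $p\geq1$, and suppose that $\dim\HH_i(Y)<\cont$ for $i\leq p$. For every stage $W$, there is a stage $W'\supseteq W$ such that the map
\[
\HH^p\big(A_W^{[n]}\big)\longrightarrow\HH^p\big(\Ab_{W'}^{\,\otimes n}\big)
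\]
is zero for all $n\geq1$.
\end{theorem}

\begin{proof}
Take $W'=W_m$, with $m$ as above. Notice that $m$ does not depend on $n$. By Proposition \ref{prop:inj}, applied to $\Ab_{W'}^{\,\otimes n}$, it suffices to show that $\HH^p_{\lc}(Y^{[n]})\to\HH^p_{\lc}(F^n)$ is zero.

Let $\boldsymbol\tau=(\tau_1,\dots,\tau_n)$ be a $q$-simplex of $F^n$, with $q\leq p$. The maps $\psi_q(\tau_j)$ all lift $b_q$, and $m\geq k$, so they are the coordinates of a map $\psi(\boldsymbol\tau):L_q\to Y^{[n]}$. Let $s_q\in C_q(\sd\Delta^q)$ be the usual signed sum of the non-degenerate $q$-simplices, which satisfies $\partial s_q=\sum_i(-1)^i(\sd\delta_i)_*s_{q-1}$. For $\varepsilon=0,1$, the formula
\[
f_\varepsilon(\boldsymbol\tau)=\psi(\boldsymbol\tau)_*(s_q\times\{\varepsilon\})
\]
defines a chain map $C_*(F^n)\to C_*(Y^{[n]})$ in degrees $\leq p$.

The image under $\psi(\boldsymbol\tau)$ of the prism on $s_q$ gives a chain homotopy between $f_0$ and $f_1$. Moreover, $f_0(\boldsymbol\tau)=\boldsymbol\tau_*\lambda_*s_q$. Since simplices are acyclic, we can choose inductively $t_q\in C_{q+1}(\Delta^q)$ with
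\[
\partial t_q=\mathrm{id}_{\Delta^q}-\lambda_*s_q-\sum_i(-1)^i(\delta_i)_*t_{q-1}~.
\]
Then $\boldsymbol\tau\mapsto\boldsymbol\tau_*t_q$ is a chain homotopy between the inclusion and $f_0$. In each degree, these maps and homotopies are fixed finite linear combinations of continuous maps between spaces of simplices. So they preserve locally constant cochains, and $f_1$ induces the restriction map on $\HH^p_{\lc}$.

By Lemma \ref{lem:position}(3), $f_1$ factors through a chain map $C_*(F^n)\to C_*(\mathcal{G})$ of the same kind, in which the image of $\rho\times\{1\}$ is placed in the component indexed by $\kappa(\rho)$. By Lemma \ref{lem:generic}, $f_1$ induces zero on $\HH^p_{\lc}$.
\end{proof}

\section{Finiteness of the fibers}\label{sec:fibers}

In this section, we deduce Theorem \ref{B} from the vanishing theorem. The argument is purely algebraic.

\subsection{Holonomy modules}
Let $\Lambda W$ be a minimal Sullivan algebra on finitely many generators. Then $\Lambda W^1$ is the Chevalley--Eilenberg algebra of a nilpotent Lie algebra $\nn=\nn_W$, of dimension $r=\dim W^1$. Let $U$ be its enveloping algebra and $I$ the augmentation ideal. For an $\nn$-module $M$, put $M[s]=\{x\in M~|~I^sx=0\}$. The module is \textit{locally nilpotent} if $M=\bigcup_sM[s]$.

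Let $\Lambda W\to E$ be a relative Sullivan algebra, with fiber $\overline{E}=\Q\otimes_{\Lambda W}E$. The part of the differential which is linear in $W^1$ makes $\HH^*(\overline{E})$ a locally nilpotent $\nn$-module, the \textit{holonomy module} \cite[Chapter 4]{FHT2}. It is compatible with base change and with tensor products over $\Lambda W$. Filtering by the degree in $\Lambda W$ gives a first quadrant spectral sequence
\begin{equation}\label{eq:ss}
E_2^{a,b}=\HH^a\big(\Lambda W;\HH^b(\overline{E})\big)\Longrightarrow\HH^{a+b}(E)~.
\end{equation}
Here $\HH^*(\Lambda W;M)$ is the cohomology of $\Lambda W\otimes M$, with the differential twisted by the action. In particular, $E_2^{0,b}$ is the space of invariants $\HH^b(\overline{E})^{\nn}$.

We also use the module $\OO=\bigcup_s(U/I^s)^*$ of polynomial functions on the unipotent group of $\nn$. This group is an affine space, and $\Lambda W^1\otimes\OO$ is its polynomial de Rham complex. Hence $\Lambda W^1\otimes\OO$ is a semifree resolution of $\Q$ over $\Lambda W^1$, generated in degree zero.

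\begin{lemma}\label{lem:modules}
Let $M$ be a locally nilpotent $\nn$-module.
\begin{enumerate}
\item If $M^{\nn}$ is finite dimensional, then so is $\HH^a(\Lambda W;M)$ for every $a$.
\item If $(M^{\otimes(r+1)})^{\nn}$ is finite dimensional, then so is $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
A linear form $\ell$ on $M$ defines a morphism of modules $M\to\OO$, by $x\mapsto(u\mapsto\ell(ux))$. If $c=\dim M^{\nn}$ is finite, we obtain in this way a morphism $M\to\OO^c$ which is injective on invariants. It is injective, since every non-zero submodule of $M$ has a non-zero invariant.

(1) The ring $\OO^*=\lim_sU/I^s$ is Noetherian, because its associated graded ring is the enveloping algebra of a finite dimensional Lie algebra. A submodule of $\OO$ is determined by its orthogonal, which is a right ideal of $\OO^*$. So $\OO$ is Artinian. Then $M'=\OO^c/M$ is Artinian too, and therefore has finite dimensional invariants. Since $\HH^{>0}(\nn;\OO)=0$, the space $\HH^{a+1}(\nn;M)$ is a quotient of $\HH^a(\nn;M')$. Induction on $a$ proves the claim when $W=W^1$. In general, $\Lambda W\otimes M$ has an increasing filtration whose quotients are shifts of $\Lambda W^1\otimes M$, one for each monomial in a basis of $W^{\geq2}$. Only finitely many of them contribute to a given degree.

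(2) Put $n=r+1$. The space $M^{\nn}$ is finite dimensional, because its $n$-th tensor power consists of invariants. Hence each $M[s]$ is finite dimensional. If $M[s]=M[s+1]$, then $M=M[s]$. So if $M$ is infinite dimensional, $\dim M[s]\geq s$ for all $s$. On the other hand, $M^{\otimes n}$ embeds into some $\OO^c$, and $\dim\OO[s]=\dim U/I^s\leq s^r$ by the Poincar\'e--Birkhoff--Witt theorem. As $M[s]^{\otimes n}\subseteq(M^{\otimes n})[ns]$, we would get $s^{r+1}\leq c\,(ns)^r$ for all $s$, which is impossible.
\end{proof}

\subsection{The finiteness theorem}

\begin{theorem}\label{thm:fibers}
Suppose that $\dim\HH_i(Y)<\cont$ for $i\leq p$. For every stage $W$, the space $\HH^j(\Ab_W)$ is finite dimensional whenever $j\,(1+\dim W^1)\leq p$.
\end{theorem}

\begin{proof}
We prove the following statement by induction on $q\leq p$:
\begin{itemize}
\item[$(P_q)$] for all stages $W$ and all $n\geq1$, the $\nn_W$-module $\HH^q\big(\Ab_W^{\,\otimes n}\big)$ has finite dimensional invariants.
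\end{itemize}
It is clear for $q=0$. Let $q\geq1$, assume $(P_b)$ for all $b<q$, and fix $W$ and $n$. Let $W'$ be given by Theorem \ref{thm:vanishing} in degree $q$.

The algebra $A_W^{[n]}$ is a relative Sullivan algebra over
\[
\Lambda W''=\Lambda W'\otimes_{\Lambda W}\cdots\otimes_{\Lambda W}\Lambda W'~,
\]
with fiber $\Ab_{W'}^{\,\otimes n}$. Its base change along the multiplication $\Lambda W''\to\Lambda W'$ is $A_{W'}^{[n]}$. So the action of $\nn_{W''}$ on $\HH^b(\Ab_{W'}^{\,\otimes n})$ restricts, along the diagonal $\nn_{W'}\to\nn_{W''}$, to the action considered in $(P_b)$. For $b<q$, its invariants are therefore finite dimensional. By Lemma \ref{lem:modules}(1), the terms $E_2^{a,b}$ of \eqref{eq:ss} over $\Lambda W''$ are finite dimensional for $b<q$. It follows that the edge map
\[
\HH^q\big(A_W^{[n]}\big)\longrightarrow\HH^q\big(\Ab_{W'}^{\,\otimes n}\big)
\]
has finite dimensional kernel. This map is zero by the choice of $W'$. Hence $\HH^q(A_W^{[n]})$ is finite dimensional.

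Now consider \eqref{eq:ss} for $\Lambda W\to A_W^{[n]}$, whose fiber is $\Ab_W^{\,\otimes n}$. Its rows $b<q$ again have finite dimensional terms, so $E_\infty^{0,q}$ has finite codimension in $E_2^{0,q}$. Since $E_\infty^{0,q}$ is a quotient of $\HH^q(A_W^{[n]})$, the space $E_2^{0,q}$ is finite dimensional. This is $(P_q)$.

Finally, let $n=1+\dim W^1$ and suppose that $nj\leq p$. The module $\HH^j(\Ab_W)^{\otimes n}$ is a submodule of $\HH^{nj}(\Ab_W^{\,\otimes n})$. We conclude by $(P_{nj})$ and Lemma \ref{lem:modules}(2).
\end{proof}

\section{The range of the rational models}

In this section, we prove Theorem \ref{A}, draw its consequences, and show that the finite type assumption cannot be dropped.

\subsection{Bounding the Malcev Lie algebra}
We say that a minimal Sullivan algebra $A=\Lambda V$ has \textit{module category at most} $N$ if the projection $A\to A/\Lambda^{>N}V$ has a retraction in the derived category of $A$-modules. This holds for the minimal model of a connected space of Lusternik--Schnirelmann category at most $N$, see \cite[Chapter 9]{FHT2}. It also holds if $\HH^{>N}(A)=0$. Indeed, $A^{>N}$ and a complement of the cocycles in $A^N$ then span an acyclic ideal which contains $\Lambda^{>N}V$.

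\begin{lemma}\label{lem:grade}
Suppose that $A$ has module category at most $N$. Let $W\subseteq V^1$ be a stage of dimension $r$ such that $\HH^j(\Ab_W)$ is finite dimensional for $j\leq r$. Then $r\leq N$.
\end{lemma}

\begin{proof}
Put $R=\Lambda W$ and $H=\HH^*(\Ab_W)$. The line $J=\Lambda^rW$ is a dg submodule of $R$, isomorphic to $\Q$ placed in degree $r$. If $r>N$, the composite $J\to A\to A/\Lambda^{>N}V$ is zero, so $J\to A$ is zero in the derived category of $R$-modules. We show that this is not the case.

By the homological perturbation lemma, the inclusion $R\to A$ extends to a quasi-isomorphism of $R$-modules $P=R\otimes H\to A$. The differential of $P$ sends $H$ into $R^{+}\otimes H$, and its component in $W\otimes H$ is the holonomy action. For degree reasons, $P'=R\otimes H^{\leq r}$ is a dg submodule. The quotient $P/P'$ lies in degrees $>r$, and $J$ has a semifree resolution generated in degree $r$, namely a shift of $R\otimes\OO$. Hence derived morphisms $J\to P'$ and $J\to P$ are in bijection.

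The space $H^{\leq r}$ is finite dimensional and the holonomy action on it is nilpotent. So $P'$ has a finite filtration whose quotients are shifts of $R$. By Poincar\'e duality for nilpotent Lie algebras, the dg module $R$ is a shift of $\mathrm{Hom}_\Q(R,\Q)$, so it is homotopically injective. The same is then true of $P'$. Thus derived morphisms $J\to P'$ are given by the degree $r$ cohomology of the subcomplex of $P'$ annihilated by $R^+$. This subcomplex is $J\otimes H^{\leq r}$, with zero differential. Our morphism corresponds to a generator of $J\otimes H^0$, so it is not zero.
\end{proof}

\begin{lemma}\label{lem:bounded}
If $\HH^{>N}(A)=0$ and $W\subseteq V^1$ is a stage, then $\HH^{>N}(\Ab_W)=0$.
\end{lemma}

\begin{proof}
The complex $\Ab_W$ is quasi-isomorphic to $A\otimes_{\Lambda W}(\Lambda W\otimes\OO)=A\otimes\OO$. The subcomplexes $A\otimes\OO[s]$ exhaust it, and their successive quotients are sums of copies of $A$.
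\end{proof}

\subsection{The converse theorem}
Let $X$ be a connected simplicial set with finite rational Betti numbers, and let $A=\Lambda V$ be its minimal model. Then $V$ has countable dimension, and $\mathfrak{m}=(V^1)^*$ is the Malcev Lie algebra of $\pi_1(X)$. It is solvable if $\pi_1(X)$ is. By \cite[Theorem 12.2]{BG}, the map $X\to Y=\langle A\rangle$ is equivalent to $X\to\Q_\infty X$. If $X$ is of finite type, it is also equivalent to $\eta_X:X\to\RL(X)$, by \cite[Section 3.1]{RiL}. The following statement therefore contains Theorem \ref{A}.

\begin{theorem}\label{thm:main}
Let $X$ be a connected simplicial set with finite rational Betti numbers. Suppose that its minimal model $A=\Lambda V$ has finite module category, or that $\mathfrak{m}$ is solvable. The following are equivalent.
\begin{enumerate}
\item The space $X$ is $\Q$-good.
\item The space $\Q_\infty X$ is nilpotent.
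\item There is a rational equivalence from $X$ to a nilpotent space.
\item The graded vector space $V$ is finite dimensional in each degree.
\item One has $\dim\HH_i(\Q_\infty X)<\cont$ for all $i$.
\end{enumerate}
If $\HH_i(X)=0$ for $i>N$, it suffices to check \textup{(5)} for $i\leq N(N+2)$.
\end{theorem}

\begin{proof}
If (4) holds, then $Y$ is nilpotent by (R1), and $X\to Y$ is a rational equivalence by (R3). So (4) implies (2) and (3). Each of (2) and (3) implies (1). Indeed, nilpotent spaces are $\Q$-good \cite[Chapter V]{BK}; moreover, $X$ is $\Q$-good as soon as $\Q_\infty X$ is, and $\Q$-goodness is invariant under rational equivalences \cite[Chapter I, \S5]{BK}. Clearly, (1) implies (5).

Assume (5). By Theorem \ref{thm:fibers}, $\HH^j(\Ab_W)$ is finite dimensional for all $j$ and all stages $W$. We claim that $V^1$ is finite dimensional.

Suppose first that $A$ has module category at most $N$. By Lemma \ref{lem:grade}, every stage contained in $V^1$ has dimension at most $N$. Since $V^1$ is an increasing union of such stages, $\dim V^1\leq N$.

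Suppose next that $\mathfrak{m}$ is solvable. Let $W_{(i)}\subseteq V^1$ be the orthogonal of the $i$-th term of its closed derived series, so that $W_{(0)}=0$. These terms are ideals, hence $dW_{(i)}\subseteq\Lambda W_{(i)}$. If $W_{(i)}$ is finite dimensional, it is a stage, and $W_{(i+1)}/W_{(i)}=\HH^1(\Ab_{W_{(i)}})$ is finite dimensional. Thus every $W_{(i)}$ is finite dimensional. As $W_{(i)}=V^1$ for large $i$, the claim follows.

In both cases $V^1$ is a stage. Its fiber $\Lambda V^{\geq2}$ is a simply connected minimal Sullivan algebra whose cohomology is finite dimensional in each degree. Such an algebra has finitely many generators in each degree: the kernel of its differential on $V^j$ injects into cohomology, and the image lies in the subalgebra generated in degrees $<j$. This proves (4).

Finally, suppose that $\HH_i(X)=0$ for $i>N$, and assume (5) only for $i\leq N(N+2)$. Let $W\subseteq V^1$ be a stage of dimension at most $N+1$. Then $\HH^j(\Ab_W)$ is finite dimensional for $j\leq N$ by Theorem \ref{thm:fibers}, and it is zero for $j>N$ by Lemma \ref{lem:bounded}. Lemma \ref{lem:grade} excludes $\dim W=N+1$. Hence $\dim V^1\leq N$, and we conclude as before by taking $W=V^1$.
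\end{proof}

\begin{Remark}
The simplicial set $Y$ has at most $\cont$ simplices. So when $X$ is $\Q$-bad, one of the groups in (5) has dimension exactly $\cont$.
\end{Remark}

\subsection{Numerical criteria}

\begin{theorem}\label{thm:numerical}
Let $X$ be a connected simplicial set with finite rational Betti numbers, such that $\HH_1(X)\neq0$ and $\HH_i(X)=0$ for $i>N$.
\begin{enumerate}
\item If $\chi(X)\neq0$, then $\dim\HH_i(\Q_\infty X)=\cont$ for some $i\leq2N$. In particular, $X$ is $\Q$-bad.
\item If $X$ is $\Q$-good, then $\dim\HH_1(X)\leq\dim\mathfrak{m}\leq N$.
\item If $N=2$, then $X$ is $\Q$-good if and only if the algebra $\HH^*(X)$ is isomorphic to $\HH^*(S^1)$ or to $\HH^*(S^1\times S^1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose that these homology groups all have dimension less than $\cont$. Let $W$ be spanned by a non-zero cocycle $v\in V^1$. By Theorem \ref{thm:fibers} and Lemma \ref{lem:bounded}, $\HH^*(\Ab_W)$ has finite total dimension. In the exact sequence $0\to vA\to A\to\Ab_W\to0$, the first term is a copy of $\Ab_W$ shifted by one. Hence $\chi(X)=0$.

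(2) By Theorem \ref{thm:main}, $W=V^1$ is a stage, say of dimension $r$, and $V$ is finite dimensional in each degree. By Lemma \ref{lem:bounded}, there is a largest $e$ with $\HH^e(\Ab_W)\neq0$. The corner term $E_2^{r,e}$ of \eqref{eq:ss} is the space of coinvariants of a non-zero finite dimensional nilpotent module. It is non-zero and it survives, so $r+e\leq N$.

(3) If $X$ is $\Q$-good, then $r\geq1$ and $r+e\leq2$. Since $\Ab_W=\Lambda V^{\geq2}$ is minimal and simply connected, this forces $e=0$ and $V^{\geq2}=0$. A nilpotent Lie algebra of dimension at most two is abelian. So $A$ is an exterior algebra on one or two generators of degree one, with zero differential. Conversely, if $\HH^*(X)$ is such an algebra, choosing cocycles for its generators shows that it is the minimal model of $X$. Theorem \ref{thm:main} then applies.
\end{proof}

\begin{Example}
The unit $\eta_X$ fails to be a rational equivalence in each of the following cases.
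\begin{enumerate}
\item The space $X$ is the blow-up of a complex torus of dimension two at a point, or the $2$-skeleton of the standard cell structure on $(S^1)^3$. Both have Euler characteristic $1$.
\item The space $X$ is a closed hyperbolic manifold of even dimension with $\HH_1(X)\neq0$.
\item The space $X$ is a closed connected manifold whose first Betti number exceeds its dimension.
\end{enumerate}
\end{Example}

\subsection{Beyond finite type}
Let $M=\Q[[x]]$, and let $T=1+xM$ act on $M$ by multiplication. We regard both as discrete groups.

\begin{theorem}\label{thm:example}
The metabelian group $\Gamma=M\rtimes T$ is not nilpotent, and $B\Gamma\to\Q_\infty B\Gamma$ is a weak equivalence.
\end{theorem}

\begin{proof}
Taking commutators with $1+x\in T$ acts on $M$ as multiplication by $x$, so $\Gamma$ is not nilpotent. The logarithm makes $T$ a rational vector space. Hence $\Gamma_m=(M/x^m)\rtimes T$ has a finite central series whose quotients are rational vector spaces. The space $B\Gamma$ is the limit of the tower of fibrations $\{B\Gamma_m\}$. By the tower lemma \cite[Chapter III, \S6]{BK}, this limit is $\Q_\infty B\Gamma$ provided that $\HH_i(\Gamma)\to\{\HH_i(\Gamma_m)\}_m$ is a pro-isomorphism for every $i$.

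Fix $n\geq1$, and let $T_n\cong\Z^n$ be the subgroup of $T$ generated by the elements $1-ax$, for $a=1,\dots,n$. We first show that
\begin{equation}\label{eq:pro}
\HH_i(T_n;M^{\otimes n})\longrightarrow\big\{\HH_i\big(T_n;(M/x^m)^{\otimes n}\big)\big\}_m
\end{equation}
is a pro-isomorphism. The coefficients are modules over $R=\Q[x_1,\dots,x_n]$, and $1-ax$ acts by
\[
\prod_{i=1}^n(1-ax_i)=1+\sum_{j=1}^n(-a)^je_j~,
\]
where the $e_j$ are the elementary symmetric polynomials. The matrix $((-a)^j)_{a,j}$ is invertible and the $e_j$ form a regular sequence. By the Koszul complex, $\HH_*(T_n;-)=\mathrm{Tor}^R_*(\overline{R},-)$ on $R$-modules, where $\overline{R}=R/(e_1,\dots,e_n)$. Each $x_i$ is nilpotent in $\overline{R}$.

The $R$-module $M^{\otimes n}$ is flat, so the source of \eqref{eq:pro} is $\overline{R}$ for $i=0$ and is zero for $i>0$. The target is the Koszul homology of $\overline{R}$ with respect to $x_1^m,\dots,x_n^m$. For $i=0$ it is $\overline{R}$ once $m$ is large. For $i>0$, the transition map from $m'$ to $m$ multiplies by non-empty products of the elements $x_j^{m'-m}$, so it vanishes for large $m'$. Thus \eqref{eq:pro} is a pro-isomorphism.

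By the Hochschild--Serre spectral sequence of $T_n\subseteq T$, the same holds with $T$ in place of $T_n$. It then holds for the natural direct summand $\Lambda^nM=\HH_n(M)$ of $M^{\otimes n}$. As $n$ was arbitrary, the Hochschild--Serre spectral sequences of $\Gamma\to T$ and $\Gamma_m\to T$ conclude the proof.
\end{proof}

\begin{Remark}
Using many units to control the homology of an affine group is an idea familiar from \cite{NS}. Here each tensor power is handled by a larger subgroup of $T$. Lemma \ref{lem:modules}(2) is what prevents this when the nilpotent quotients have finite rank.
\end{Remark}

\begin{Remark}[The remaining case]\label{rem:open}
Suppose that a connected $\Q$-good space of finite type has a non-nilpotent completion. By Theorem \ref{thm:main} and its proof, it has infinite category, and $\mathfrak{m}$ is infinite dimensional while all the terms of its closed derived series have finite codimension. Moreover, every $\Ab_W$ has finite dimensional cohomology in each degree. These conditions are not contradictory. By Goncharova's theorem \cite{Gon}, the last one holds for the continuous cochains of the Lie algebra $x^2\Q[[x]]\,\partial_x$. Removing the hypotheses of Theorem \ref{A} would therefore require an obstruction finer than Theorem \ref{B}.
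\end{Remark}

\end{document}
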